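\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\HH}{\boldsymbol{H}^{\infty}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal rates for functions with singularities]
{Optimal rates of rational approximation for functions of several variables with singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 41A20, 41A25; Secondary 41A63, 14P10, 32U05, 65D15}
\keywords{Rational approximation, root-exponential convergence, semialgebraic function, arc-analytic function, Hardy space}

\begin{abstract}
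Rational functions of degree $n$ approximate a function of one variable with algebraic singularities with error $\exp(-c\sqrt{n})$.
We determine when this rate persists in several variables, where the singular set may be curved and may have cusps and crossings.
For every continuous semialgebraic function on a cube, the minimum error either vanishes for large $n$, or is $\exp(-\Theta(n))$, or is $\exp(-\Theta(\sqrt{n}))$.
The last case occurs exactly when the function is not arc-analytic.
A piecewise analytic function admits the rate $\exp(-c\sqrt{n})$ if and only if its singular set lies in an algebraic hypersurface.
It always admits the rate $\exp(-cn^{1/3})$, and the exponent $1/3$ is best possible.
We also show that the root-exponential rate is optimal in weighted Hardy spaces over bounded domains defined by arbitrary polynomial inequalities.
\end{abstract}

\maketitle

\section{Introduction}

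The subject of this paper is uniform approximation of functions that are analytic except on a set of lower dimension.
We ask how fast rational functions can converge to such a function, and how the answer depends on the shape of the singular set.

In one variable the answer is classical.
Newman~\cite{Newman} proved that the minimum error for $|x|$ on $[-1,1]$ lies between two quantities of the form $\exp(-c\sqrt{n})$, where $n$ is the degree.
This \emph{root-exponential} rate extends to piecewise analytic functions and to algebraic branch points~\cite{Ganelius,Gonchar67,SzuszTuran}.
Tanaka, Okayama, and Sugihara~\cite{TOS} treated a whole space of functions with endpoint singularities at once.
They considered the functions that are analytic in
\[
\varLambda_d=\left\{z\in\C \ \middle|\ \left|\arg\frac{1+z}{1-z}\right|<d\right\}
\]
and bounded there by a multiple of $|1-z^2|^{\mu/2}$, and gave an explicit formula of optimal order.
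For suitable parameters their approximant is a rational function.

Much less is known in several variables.
Tensor products and compositions of univariate approximants handle singularities on coordinate hyperplanes and special functions such as $|p(x)|$ with a polynomial $p$.
They give no root-exponential bound for a general algebraic function, for example the distance to an algebraic surface or an eigenvalue of a matrix.
Such a function need not be expressible by radicals.
Even if it is, every composition multiplies the degrees and lowers the exponent of $n$.

We show that the exponent does not depend on the dimension or on the complexity of the singularities, provided that they are algebraic.
For a continuous semialgebraic function $f$ on a cube, the minimum error $R_n(f)$ satisfies, for large $n$,
\[
R_n(f)=
\begin{cases}
0 & \text{if $f$ is rational},\\
\exp(-\Theta(n)) & \text{if $f$ is arc-analytic but not rational},\\
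\exp(-\Theta(\sqrt{n})) & \text{if $f$ is not arc-analytic}.
\end{cases}
\]
Here $\Theta(a_n)$ denotes a quantity between two positive constant multiples of $a_n$.
We also prove a converse that has no counterpart in one variable:
if a piecewise analytic function admits root-exponential approximation, then its singular set lies in an algebraic hypersurface.
Thus $|x_2-x_1^2|$ admits the root-exponential rate and $|x_2-\sin x_1|$ does not.

Section~\ref{sec:pre} introduces the function classes, reviews earlier work, and lists the theorems that we quote.
In Section~\ref{sec:main} we state three theorems and derive the first two from a series of lemmas.
Section~\ref{sec:proofs} contains the proofs of the lemmas and of the third theorem, except for one lemma that uses resolution of singularities and is proved in Appendix~\ref{sec:app}.
Section~\ref{sec:ex} gives examples, and Section~\ref{sec:concl} lists what remains open.

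\section{Mathematical preliminaries and existing results}
\label{sec:pre}

\subsection{Minimum error $R_n(f)$}

Let $s\ge1$ and $I:=[-1,1]^s$.
A rational function of degree at most $n$ is a quotient $r=P/Q$ of polynomials of total degree at most $n$.
An estimate of $r(x)$ always includes the assertion $Q(x)\ne0$.
For a function $f$ on $K\subset\R^s$, we put
\[
R_n(f;K):=\inf_{\deg r\le n}\ \sup_{x\in K}|f(x)-r(x)|,\qquad R_n(f):=R_n(f;I),
\]
where $Q$ has no zero on $K$.
Functions and coefficients are real, except in Theorems~\ref{thm:TOS} and~\ref{thm:hardy} and where we say otherwise.

A function is called analytic on a box if it is real analytic in a connected neighborhood of the box.
An algebraic hypersurface is the zero set of a nonzero polynomial.
The letter $T$ denotes a large parameter.
The letters $c$ and $C$ denote positive constants, independent of $n$ and $T$, whose values may change from line to line.

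\subsection{Function classes}

A set is \emph{semialgebraic} if it is a finite union of sets defined by finitely many polynomial equations and inequalities.
A function is semialgebraic if its graph is.

\begin{defn}
Let $f:I\to\R$ be continuous.
We call $f$ \emph{rational} if $Qf=P$ on $I$ for some polynomials $P$ and $Q\not\equiv0$; the polynomial $Q$ may have zeros in $I$.
Following Kurdyka~\cite{Kurdyka}, we call $f$ \emph{arc-analytic} if $f\circ\gamma$ is analytic for every analytic map $\gamma:(-1,1)\to I$.
\end{defn}

Let $g_1,\dots,g_L$ be analytic on a closed box $K$, none of them identically zero.
For $\sigma\in\{\pm1\}^L$, we write
\begin{equation}
\label{eq:cells}
\varDelta:=g_1\cdots g_L,\qquad
\varOmega_\sigma:=\{x\in K\mid \sigma_l\,g_l(x)>0\ \ (l=1,\dots,L)\}.
\end{equation}

\begin{defn}
A continuous function $f$ on $K$ is \emph{elementary} if, for some such $g_1,\dots,g_L$, it agrees on each $\varOmega_\sigma$ with a function $f_\sigma$ that is analytic on $K$.
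A function on $I$ is \emph{piecewise analytic} if every point of $I$ has a box neighborhood, relative to $I$, on which the function is elementary.
Its \emph{singular set} $\varSigma(f)$ consists of the interior points of $I$ near which it is not analytic.
\end{defn}

An elementary function is Lipschitz continuous, because a generic segment meets $\{\varDelta=0\}$ in finitely many points.
Hence so is a piecewise analytic function.

\begin{defn}
Let $0<d<\pi$ and $\mu>0$.
Let $q=(q_1,\dots,q_m)$ be real polynomials in $s$ variables with $q_j(z)=z_j$ for $j\le s$.
We put
\[
\varLambda_d(q):=\{z\in\C^s\mid q(z)\in\varLambda_d^m\},\qquad
\varOmega(q):=\varLambda_d(q)\cap\R^s,\qquad
W:=\prod_{i=1}^m(1-q_i^2).
\]
The space $\HH(\varLambda_d(q),w_\mu)$ consists of the holomorphic functions on $\varLambda_d(q)$ for which
$\|f\|:=\sup|f|/|W|^{\mu/2}$ is finite.
\end{defn}

For $s=m=1$ this is the space $\HH(\varLambda_d,w_\mu)$ of~\cite{TOS}.
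In general $\varOmega(q)=\{x\mid |q_i(x)|<1\ (1\le i\le m)\}$.
Every subset of the open cube defined by strict polynomial inequalities $p_i>0$ has this form: take $q_{s+i}=1-\varepsilon p_i$ with small $\varepsilon>0$.

\subsection{Results in one variable}

We use the following special case of the main theorem of~\cite{TOS}, with $\mu=\nu=1$ in the notation of that paper.

\begin{thm}[\cite{TOS}]
\label{thm:TOS}
Let $d=\pi/(2\ell)$ with a positive integer $\ell$.
For large $N$ there is a linear formula $A_Ng=\sum_{k}g(\beta_k)\phi_k$ with $2N$ points $\beta_k\in(-1,1)$ such that
\[
\sup_{x\in(-1,1)}|g(x)-A_Ng(x)|\le C\exp(-\sqrt{\pi dN})\,\|g\|
\qquad(g\in\HH(\varLambda_d,w_1)).
\]
The functions $\phi_k$ are rational of degree $O(N)$, with a common denominator that has no zero on $[-1,1]$.
\end{thm}

The next two lemmas are versions of the two halves of Newman's argument~\cite{Newman}.

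\begin{lem}
\label{lem:step}
\textup{(a)} Fix $0<\delta<\pi/2$.
There is a real rational function $H_T$ of degree $O(T^2)$ such that $0\le H_T\le1$ on $\R$ and
\[
|H_T(t)-1|\le\ee^{-T},\qquad |H_T(-t)|\le\ee^{-T}
\]
for all complex $t$ with $\ee^{-T}\le|t|\le\ee^{T}$ and $|\arg t|\le\pi/2-\delta$.

\textup{(b)} In the setting of \eqref{eq:cells}, fix $A\ge1$.
There are rational functions $\chi_\sigma$ that differ from the indicator functions of $\varOmega_\sigma$ by at most $\ee^{-AT}$ on $\{x\in K\mid|\varDelta(x)|\ge\ee^{-T}\}$.
Their degrees are $O(T^3)$, and $O(T^2)$ if the $g_l$ are polynomials.
\end{lem}

\begin{proof}
(a) Put $\varPi(t)=\prod_{|k|\le\lceil T\rceil}(t+\ee^k)^{2\ell}$ and $H_T(t)=\varPi(t)/(\varPi(t)+\varPi(-t))$.
In the stated region all the quotients $|t-\ee^k|/|t+\ee^k|$ are at most $1$.
The one with $k$ nearest to $\log|t|$ is bounded by a constant less than $1$ that depends only on $\delta$.
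Hence $|\varPi(-t)/\varPi(t)|\le\ee^{-T}/2$ for a suitable $\ell=O(T)$.
It remains to note that $H_T(-t)=1-H_T(t)$.

(b) If $g_l$ is a polynomial, let $\tilde g_l=g_l$.
Otherwise let $\tilde g_l$ be a polynomial of degree $O(T)$ within $\ee^{-2T}$ of $g_l$ on $K$; see (F3) below.
On the set in question $|g_l|\ge c\ee^{-T}$.
So we can take $\chi_\sigma=\prod_lH_{(A+1)T}(\sigma_l\tilde g_l)$.
\end{proof}

\begin{lem}
\label{lem:count}
Let $\varPhi\not\equiv0$ be a complex rational function of one variable, of degree at most $n$.
Let $|\omega|=1$ and $0<\rho\le1/4$, and suppose that $|\varPhi(\omega t)|\ge\ee^{\lambda}|\varPhi(t)|$ for $\rho^2\le t\le\rho$.
If $\nu$ is the number of zeros and poles of $\varPhi$ in $|t|\le\sqrt\rho$, counted with multiplicity, then
\[
\lambda\log\frac1\rho\le\frac{\pi^2}{2}\,\nu+6n\sqrt\rho .
\]
\end{lem}

\begin{proof}
Integrate $\log|\varPhi(\omega t)/\varPhi(t)|$ over $[\rho^2,\rho]$ with respect to $\dd t/t$.
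A zero or pole $a$ contributes at most
\[
\int_{\rho^2}^{\rho}\log\left|\frac{t+|a|}{t-|a|}\right|\frac{\dd t}{t}
\le\int_0^\infty\log\left|\frac{t+1}{t-1}\right|\frac{\dd t}{t}=\frac{\pi^2}{2}.
\]
If $|a|>\sqrt\rho$, the first logarithm is at most $3t/|a|$, and the contribution is at most $3\sqrt\rho$.
There are at most $2n$ zeros and poles.
\end{proof}

\subsection{Further earlier work}

For $x^\alpha$ on $[0,1]$, Stahl~\cite{Stahl} found the strong asymptotics of the minimum error.
Root-exponential approximation at corners of plane domains, by rational functions of one complex variable, is treated in~\cite{GopalTrefethen,Xiang}.

Boull\'e, Herremans, and Huybrechs~\cite{BHH} studied rational functions of several real variables with curves of clustered poles.
They used tensor products for straight singular lines and explored curved ones numerically.
Telgarsky~\cite{Telgarsky} approximated ReLU networks within $\varepsilon$ by rational functions of degree polynomial in $\log(1/\varepsilon)$, with an exponent that grows with the depth.
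For semialgebraic sets, Binyamini and Novikov~\cite{BN} obtained descriptions to accuracy $\varepsilon$ by a polylogarithmic number of analytic charts, which is a piecewise kind of approximation.
Bierstone and Milman~\cite{BM90} proved that semialgebraic arc-analytic functions become analytic after blowings-up.

\subsection{Quoted theorems}

\begin{enumerate}
\item[(F1)] \cite[Chapter 2]{BCR}.
Projections of semialgebraic sets are semialgebraic.
A semialgebraic set has finitely many connected components, and they are semialgebraic.
A continuous semialgebraic function $f$ on a compact set is H\"older continuous, satisfies $P(x,f(x))=0$ for a nonzero polynomial $P$, and has a continuous semialgebraic extension to $\R^s$.

\item[(F2)] \cite{BM88}.
The zero set of a nonzero real analytic function is a smooth analytic hypersurface outside a closed set that is a locally finite union of submanifolds of codimension at least two.
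If $f$ is continuous and semialgebraic and $\gamma$ is an analytic arc in its domain, then for some $N$ both functions $f(\gamma(\pm t^N))$, $t\ge0$, extend analytically to a neighborhood of $t=0$.

\item[(F3)] (Bernstein--Walsh--Siciak; \cite{Klimek,Siciak}).
Let $V\subset\R^s$ be a closed ball.
For compact $K\subset\C^s$, polynomials of degree at most $n$ satisfy $\max_K|P|\le C^n\max_V|P|$.
A function that is analytic near a compact subset of $\R^m$ can be approximated there within $\ee^{-T}$ by polynomials of degree $O(T)$.
Finally, let $V$ lie in a coordinate chart of a connected complex manifold $Y$, and let $K\subset Y$ be compact.
Then there are a compact $K'\subset Y$ and $\theta\in(0,1)$ such that
$\max_K|\varPsi|\le(\max_V|\varPsi|)^\theta(\max_{K'}|\varPsi|)^{1-\theta}$ for all holomorphic $\varPsi$ on $Y$.

\item[(F4)] (Hironaka~\cite{Hironaka}; see \cite[Chapter 3]{BCR} for the real affine form).
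For a nonzero real polynomial $\varDelta$ there are a nonsingular real algebraic set $X\subset\R^m$ and a proper regular map $\pi:X\to\R^s$, biregular over $\{\varDelta\ne0\}$, such that $\varDelta\circ\pi$ is a monomial times a unit in suitable analytic coordinates centered at any given point of $X$.

\item[(F5)] (Abhyankar--Jung; \cite{PR}).
If a monic polynomial has convergent power series in $u_1,\dots,u_s$ as coefficients and its discriminant is a monomial times a unit, then its roots are convergent power series in $u_1^{1/N},\dots,u_s^{1/N}$ for some $N$.

\item[(F6)] (Ohsawa--Takegoshi~\cite{OT}).
Let $D\subset\C^m$ be bounded and pseudoconvex, and let $H$ be a complex linear subspace.
Every square integrable holomorphic function $f$ on $D\cap H$ has a holomorphic extension $F$ to $D$ with $\|F\|_{L^2(D)}\le C\|f\|_{L^2(D\cap H)}$.

\item[(F7)] (Bombieri~\cite{Bombieri}; see also \cite[Section 4.4]{Hormander}).
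If $\varphi\not\equiv-\infty$ is plurisubharmonic on $\C^s$, there is an entire function $F\not\equiv0$ such that $|F|^2\ee^{-\varphi}(1+|z|^2)^{-3s}$ is integrable over $\C^s$.
\end{enumerate}

\subsection{Contribution of this paper}

Theorem~\ref{thm:semialg} extends Newman's theorem to all continuous semialgebraic functions and classifies their rates.
Theorem~\ref{thm:piecewise} characterizes the piecewise analytic functions for which the univariate rate survives.
Theorem~\ref{thm:hardy} carries the rate of Theorem~\ref{thm:TOS} over to the domains $\varOmega(q)$.
To the best of our knowledge, all three are new for $s\ge2$.
In contrast to~\cite{Stahl,TOS}, we determine the power of $n$ in the exponent but not the constant in front of it.

\section{Rates of rational approximation in several variables}
\label{sec:main}

\subsection{Main results}

\begin{thm}
\label{thm:semialg}
Let $f:I\to\R$ be continuous and semialgebraic.
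Exactly one of the following cases occurs, and the estimates hold for all large $n$.
\begin{enumerate}
\item[(i)] $f$ is rational, and $R_n(f)=0$.
\item[(ii)] $f$ is arc-analytic but not rational, and $\ee^{-Cn}\le R_n(f)\le\ee^{-cn}$.
\item[(iii)] $f$ is not arc-analytic, and $\ee^{-C\sqrt n}\le R_n(f)\le\ee^{-c\sqrt n}$.
\end{enumerate}
\end{thm}

\begin{rem}
By the extension property in (F1), it follows that $R_n(f;K)\le\ee^{-c\sqrt n}$ for large $n$, for every continuous semialgebraic function on every compact set $K\subset\R^s$.
\end{rem}

\begin{thm}
\label{thm:piecewise}
Let $f$ be piecewise analytic on $I$, with $\varSigma(f)\ne\emptyset$.
\begin{enumerate}
\item[(i)] If $\varSigma(f)$ lies in an algebraic hypersurface, then $\ee^{-C\sqrt n}\le R_n(f)\le\ee^{-c\sqrt n}$ for large $n$.
\item[(ii)] Otherwise $n^{-1/2}\log R_n(f)\to0$ as $n\to\infty$.
\item[(iii)] In both cases $R_n(f)\le\exp(-cn^{1/3})$ for large $n$.
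For each $s\ge2$ there is a piecewise analytic $f$ with $R_n(f)\ge\exp(-C(n\log n)^{1/3})$ for infinitely many $n$.
\end{enumerate}
\end{thm}

\begin{thm}
\label{thm:hardy}
Suppose that $\varOmega(q)\ne\emptyset$.
For large $n$, the unit ball of $\HH(\varLambda_d(q),w_\mu)$ satisfies
\[
\ee^{-C\sqrt n}\le\sup_{\|f\|\le1}R_n(f;\varOmega(q))\le\ee^{-c\sqrt n}.
\]
The upper bound is attained by a linear formula $f\approx\sum_{j=1}^Mf(x_j)\phi_j$ with $M=\binom{n+s}{s}$ sampling points $x_j\in\varOmega(q)$ and rational functions $\phi_j$ having a common denominator, all of degree at most $n$.
\end{thm}

\subsection{Lemmas}

The upper bounds rest on the observation that a much weaker kind of approximation suffices.

\begin{defn}
A continuous function $f$ on a box $K$ is \emph{weakly approximable with degree $n(T)$} if there are a function $\varDelta\not\equiv0$, analytic on $K$, and an integer $J\ge1$ with the following property.
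For every large $T$ there are rational functions $r_1,\dots,r_J$ of degree at most $n(T)$ such that, at each $x\in K$ with $|\varDelta(x)|\ge\ee^{-T}$, the inequality $|r_j(x)-f(x)|\le C\ee^{-T}$ holds for at least $3J/4$ indices $j$.
\end{defn}

Nothing is required near $\{\varDelta=0\}$.
The exceptional indices may depend on $x$, and the corresponding $r_j$ may have poles at $x$.

\begin{lem}
\label{lem:glue}
Let $f$ be H\"older continuous on a box $K$ and weakly approximable with degree $n(T)\ge1$.
For large $T$ there is a rational function $r$ of degree at most $Cn(T)$, whose denominator is positive on $\R^s$, such that $|f-r|\le\ee^{-cT}$ on $K$.
\end{lem}

\begin{lem}
\label{lem:trace}
Every continuous semialgebraic function on $I$ is weakly approximable with degree $O(T^2)$.
\end{lem}

\begin{lem}
\label{lem:blow}
Every continuous semialgebraic arc-analytic function on $I$ is weakly approximable with degree $O(T)$.
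\end{lem}

The lower bounds come from the following lemmas.

\begin{lem}
\label{lem:arc}
Let $g$ be continuous on $(-\delta,\delta)$ and not analytic at $0$.
Suppose that for some $N$ both functions $g(\pm t^N)$, $t\ge0$, extend analytically to a neighborhood of $0$.
Then, for large $n$, every complex rational function $r$ of degree at most $n$ satisfies $\sup_{0<|t|<\delta}|g(t)-r(t)|\ge\ee^{-C\sqrt n}$.
\end{lem}

\begin{lem}
\label{lem:geom}
If $f$ is continuous, semialgebraic, and arc-analytic on $I$ but not rational, then $R_n(f)\ge\ee^{-Cn}$ for large $n$.
\end{lem}

\begin{lem}
\label{lem:alg}
Let $f$ be elementary on $I$ with $\varSigma(f)\ne\emptyset$.
Then $R_n(f)\ge\ee^{-C\sqrt n}$ for large $n$.
If $R_n(f)<\ee^{-c_0\sqrt n}$ for some $c_0>0$ and infinitely many $n$, then $\varSigma(f)$ lies in an algebraic hypersurface.
\end{lem}

\begin{lem}
\label{lem:third}
Let $s\ge2$.
Put $k_1=3$ and $k_{j+1}=2^{k_j}$, and let $\tau_k$ be the Chebyshev polynomial of degree $k$.
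Then
\[
f(x)=\Bigl|x_2-\sum_{j=1}^\infty\ee^{-k_j}\tau_{k_j}(x_1)\Bigr|
\]
is elementary on $I$, and $R_n(f)\ge\exp(-C(n\log n)^{1/3})$ for infinitely many $n$.
\end{lem}

\subsection{Proof of Theorem~\ref{thm:semialg}}

By (F1), $f$ is H\"older continuous.
If $Qf=P$, then $f$ is weakly approximable with bounded degree: take $\varDelta=Q$, $J=1$, and $r_1=P/Q$.
Letting $T\to\infty$ in Lemma~\ref{lem:glue} gives $R_n(f)=0$ for large $n$.
The upper bounds in (ii) and (iii) follow from Lemma~\ref{lem:glue} together with Lemmas~\ref{lem:blow} and~\ref{lem:trace}, respectively.
The lower bound in (ii) is Lemma~\ref{lem:geom}.

Now let $\gamma_0$ be an analytic arc in $I$ such that $f\circ\gamma_0$ is not analytic at $0$.
By (F2), $f\circ\gamma_0$ has convergent Puiseux expansions on both sides of $0$.
Either one of them contains a noninteger power, or they are two different power series.
In both cases there is an integer $k$ such that $f\circ\gamma_0$ does not agree with any polynomial up to $O(|t|^k)$.

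Let $\gamma$ be a Taylor polynomial of $\gamma_0$ of high order.
It lies in $I$ for small $|t|$, because each function $1-\gamma_{0,j}^2$ either vanishes identically or has a positive leading term of even order.
H\"older continuity gives $f\circ\gamma-f\circ\gamma_0=O(|t|^k)$, so $f\circ\gamma$ is not analytic at $0$.
If $r$ has degree at most $n$, then $r\circ\gamma$ has degree at most $n\deg\gamma$.
Hence Lemma~\ref{lem:arc} gives the lower bound in (iii).
This bound also shows that (i) and (iii) exclude each other.
\qed

\subsection{Proof of Theorem~\ref{thm:piecewise}}

Cover $I$ by the relative interiors of finitely many boxes on which $f$ is elementary.
Applying Lemma~\ref{lem:alg} to these boxes gives (ii) and the lower bound in (i).
The example in (iii) is Lemma~\ref{lem:third}.

We prove the upper bounds first on one such box $K$.
Let $\tilde f_\sigma$ be polynomials of degree $O(T)$ within $\ee^{-T}$ of $f_\sigma$ on $K$.
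With $\chi_\sigma$ from Lemma~\ref{lem:step}(b), the function
\begin{equation}
\label{eq:sum}
\sum_\sigma\chi_\sigma\tilde f_\sigma
\end{equation}
shows that $f$ is weakly approximable on $K$ with degree $O(T^3)$.

Suppose in addition that $\varSigma(f)\subset\{p=0\}$ for a nonzero polynomial $p$.
On each component of $(\operatorname{int}K)\setminus\{p=0\}$, the function $f$ is analytic and agrees with some $f_\sigma$ on an open subset, hence on the whole component.
By (F1) we can choose new functions $g_l$ that are polynomials, such that each new set $\varOmega_\sigma$ lies in one component.
Then \eqref{eq:sum} has degree $O(T^2)$.

Let $b=2$ in case (i) and $b=3$ in general.
Divide $I$ by a grid into boxes $K'$, each contained in one of the boxes $K$.
By Lemma~\ref{lem:glue}, there is a rational function $r_{K'}$ of degree $O(T^b)$, without real poles, within $\ee^{-T}$ of $f$ on $K'$.
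The function $r^*_{K'}=r_{K'}/(1+\ee^{-T}r_{K'}^2)$ is within $C\ee^{-T}$ of $f$ on $K'$, and it is bounded by $\ee^{T/2}$ on $\R^s$.
Apply Lemma~\ref{lem:step}(b) with $A=2$ to the affine functions that define the grid.
The sum $\sum_{K'}\chi_{K'}r^*_{K'}$ shows that $f$ is weakly approximable on $I$ with degree $O(T^b)$.
A last application of Lemma~\ref{lem:glue} gives $R_n(f)\le\exp(-cn^{1/b})$.
\qed

\section{Proofs of the lemmas and of Theorem~\ref{thm:hardy}}
\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:glue}}

We evaluate the given approximants at finitely many points close to $x$.
Most of the values are accurate, and we combine them by a rational substitute for the median.

\subsubsection*{Step 1: removal of poles}
Replace each $r_j=P_j/Q_j$ by $P_jQ_j/(Q_j^2+\delta)$.
Every point of the compact set $\{x\in K\mid|\varDelta(x)|\ge\ee^{-T}\}$ has a neighborhood in $K$ on which, for at least $3J/4$ fixed indices, $|Q_j|$ is bounded below and $|r_j-f|\le C\ee^{-T}$.
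Finitely many such neighborhoods cover the set.
So for small $\delta>0$ the new functions satisfy the hypothesis, with a larger $C$.
Their denominators are positive on $\R^s$.

\subsubsection*{Step 2: shifts}
By compactness there is $M$ such that $\varDelta$ vanishes to order at most $M$ at every point of $K$.
The largest Taylor coefficient of order at most $M$ is then bounded below on $K$.
Let $m=\binom{M+s}{s}$.
Choose $v_1,\dots,v_{4m}\in K$ such that no nonzero polynomial of degree at most $M$ vanishes at $m$ of them; generic points have this property.
By equivalence of norms, every such polynomial $D$ satisfies $|D(v_l)|\ge c\max_K|D|$ for more than $3m$ indices $l$.

Let $\eta=\ee^{-T/(M+1)}$.
Uniformly in $x,v\in K$, Taylor's formula gives
\[
\varDelta(x+\eta(v-x))=D(v)+O(\eta^{M+1}),
\]
where $D$ depends on $x$ and $\eta$, has degree at most $M$, and satisfies $\max_K|D|\ge c\eta^M$.
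Hence, for large $T$, more than $3m$ of the points $x_l:=x+\eta(v_l-x)\in K$ satisfy $|\varDelta(x_l)|\ge\eta^{M+1}=\ee^{-T}$.

Denote the $A:=4mJ$ functions $x\mapsto r_j(x_l)$ by $\rho_1,\dots,\rho_A$.
They are rational of degree at most $2n(T)$.
By H\"older continuity, there is $\varepsilon=\ee^{-cT}$ such that, at every $x\in K$, at least $9A/16>A/2$ of the numbers $\rho_a(x)$ are within $\varepsilon$ of $f(x)$.

\subsubsection*{Step 3: majority}
Let $S$ run over the subsets of $\{1,\dots,A\}$ with more than $A/2$ elements, and put
\[
V_S:=\sum_{a,b\in S}(\rho_a-\rho_b)^2,\qquad
r:=\frac{\sum_S\rho_{\min S}\,(\varepsilon^2+V_S)^{-1}}{\sum_S(\varepsilon^2+V_S)^{-1}}.
\]
Since $A$ is fixed, $r$ has degree at most $Cn(T)$, and its denominator is positive on $\R^s$.

Fix $x\in K$.
Each $S$ contains an accurate index, so $|\rho_{\min S}-f|\le\varepsilon+\sqrt{V_S}$ at $x$.
The set of all accurate indices is one of the sets $S$, and for it $V_S\le4A^2\varepsilon^2$.
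Since $(\varepsilon+\sqrt V)/(\varepsilon^2+V)\le2/\varepsilon$ for $V\ge0$, we obtain
\[
|r(x)-f(x)|\le2^A\cdot\frac{2}{\varepsilon}\cdot(1+4A^2)\,\varepsilon^2=C\varepsilon .
\]
\qed

\subsection{Proof of Lemma~\ref{lem:trace}}

The value $f(x)$ is a root of a polynomial whose coefficients are polynomials in $x$.
We sum over \emph{all} complex roots, with weights that are nearly $1$ at $f(x)$ and nearly $0$ at the other roots.
A symmetric sum is rational in $x$, so no approximant has to be composed with another.

By Thom's lemma~\cite{BCR}, real roots are distinguished by the signs of the derivatives.
We need the following complex version.

\begin{lem}
\label{lem:thom}
For every $D$ there is $\theta_0\in(0,\pi/2)$ with the following property.
Let $P$ be a complex polynomial of degree $D$ in one variable, and let $y_1\ne y_2$ be roots at which none of $P',\dots,P^{(D)}$ vanishes.
Then $|\arg(P^{(k)}(y_2)/P^{(k)}(y_1))|\ge\theta_0$ for some $k\in\{1,\dots,D\}$.
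\end{lem}

\begin{proof}
An affine change of variable preserves the quotients, so we may assume $y_1=0$ and $y_2=1$.
If the lemma is false, a limit of normalized counterexamples is a polynomial $P\not\equiv0$ with $P(0)=P(1)=0$ and $P^{(k)}(1)\overline{P^{(k)}(0)}\ge0$ for all $k\ge1$.
Thus $P^{(k)}(0)$ and $P^{(k)}(1)$ lie on a common closed ray from the origin.

Let $u$ be the real or the imaginary part of $P$ on $\R$.
Then $u^{(k)}(0)u^{(k)}(1)\ge0$ for all $k\ge1$.
If $u^{(k+1)}$ does not change sign on $[0,1]$, then $u^{(k)}$ is monotone there and does not change sign either.
By descending induction, $u$ is monotone on $[0,1]$.
As $u(0)=u(1)=0$, we get $u\equiv0$, a contradiction.
\end{proof}

\subsubsection*{Step 1: partition}
By (F1), the graph of $f$ lies in the zero set of a nonzero polynomial in $(x,y)$.
Let $\mathcal P$ be the set of its irreducible factors that involve $y$.
For $P\in\mathcal P$, write $D_P$ for its degree in $y$ and $P^{(k)}$ for its derivatives in $y$.
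By irreducibility, the resultants of $P$ and $P^{(k)}$ with respect to $y$, $1\le k\le D_P$, are nonzero polynomials in $x$.
For $\epsilon\in\{\pm1\}^{D_P}$, the set
\[
U_{P,\epsilon}:=\{x\in I\mid P(x,f(x))=0,\ \ \epsilon_kP^{(k)}(x,f(x))>0\ \ (1\le k\le D_P)\}
\]
is semialgebraic.

Let $g_1,\dots,g_L$ consist of the irreducible factors that do not involve $y$, the leading coefficients in $y$ of all $P\in\mathcal P$, the resultants above, and the nonzero polynomials in a description of the sets $U_{P,\epsilon}$.
Define $\varDelta$ and $\varOmega_\sigma$ by \eqref{eq:cells}.
Each point with $\varDelta\ne0$ lies in some $U_{P,\epsilon}$, and membership depends only on the signs of the $g_l$.
So each nonempty $\varOmega_\sigma$ is contained in some $U_{P_\sigma,\epsilon_\sigma}$.

Suppose that $x\in I$ and $|\varDelta(x)|\ge\ee^{-T}$.
Then every $|g_l(x)|$ is at least $c\ee^{-T}$.
In particular, the roots $y$ of $P(x,\cdot)$ are simple and are bounded by $C\ee^{T}$.
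The resultant of $P$ and $P^{(k)}$ is a power of the leading coefficient times $\prod_yP^{(k)}(x,y)$.
Hence there is a constant $A\ge1$ such that
\begin{equation}
\label{eq:size}
|y|\le\ee^{AT},\qquad \ee^{-AT}\le|P^{(k)}(x,y)|\le\ee^{AT}
\end{equation}
for all $P\in\mathcal P$, all complex roots $y$, and $1\le k\le D_P$.

\subsubsection*{Step 2: the approximants}
Choose $\theta_0$ so that Lemma~\ref{lem:thom} holds for all the degrees $D_P$, and put
\[
J:=4\sum_{P\in\mathcal P}D_P^2,\qquad
\theta_j:=\frac{j\theta_0}{J+1},\qquad
\delta:=\frac{\theta_0}{3(J+1)}.
\]
With $H=H_{3AT}$ from Lemma~\ref{lem:step}(a), let
\[
X_j(t):=H(\ii\ee^{-\ii\theta_j}t)\,H(-\ii\ee^{\ii\theta_j}t)\qquad(j=1,\dots,J).
\]
This is a real rational function of degree $O(T^2)$.
If $\ee^{-AT}\le|t|\le\ee^{AT}$ and $t$ makes an angle of at least $\delta$ with both lines $\ee^{\pm\ii\theta_j}\R$, then $X_j(t)$ is within $3\ee^{-3AT}$ of the indicator function of the sector $|\arg t|<\theta_j$.

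Take $\chi_\sigma$ from Lemma~\ref{lem:step}(b) with accuracy $\ee^{-3AT}$.
Summing over the $\sigma$ with $\varOmega_\sigma\neq\emptyset$, define
\begin{equation}
\label{eq:trace}
r_j(x):=\sum_\sigma\chi_\sigma(x)\sum_{y:\,P_\sigma(x,y)=0}\ y\prod_{k=1}^{D_{P_\sigma}}X_j\bigl(\epsilon_{\sigma,k}P_\sigma^{(k)}(x,y)\bigr).
\end{equation}

Put the inner sum over a common denominator.
Its numerator and denominator are then real polynomials of degree $O(T^2)$ in $x$ and the roots, and they are symmetric in the roots.
They are therefore polynomials of degree $O(T^2)$ in $x$ and the elementary symmetric functions of the roots.
The latter are fixed rational functions of $x$, whose denominator is the leading coefficient of $P_\sigma$.
Hence $r_j$ is a real rational function of degree $O(T^2)$.

\subsubsection*{Step 3: accuracy}
Fix $x$ with $|\varDelta(x)|\ge\ee^{-T}$.
There are $J/4$ numbers $P^{(k)}(x,y)$ in \eqref{eq:size}.
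Each makes an angle less than $\delta$ with one of the lines $\ee^{\pm\ii\theta_j}\R$ for at most one $j$.
So for at least $3J/4$ indices $j$, every factor $X_j$ in \eqref{eq:trace} is within $3\ee^{-3AT}$ of its indicator value, and no denominator vanishes.

For such $j$, all inner sums are bounded by $C\ee^{AT}$.
The terms with $x\notin\varOmega_\sigma$ thus contribute $O(\ee^{-2AT})$.
Consider the $\sigma$ with $x\in\varOmega_\sigma$.
At the root $y=f(x)$, all arguments of $X_j$ are positive, so the product is $1+O(\ee^{-3AT})$.
At any other root, Lemma~\ref{lem:thom} shows that one argument lies outside the sector $|\arg t|<\theta_0$, so the product is $O(\ee^{-3AT})$.
Hence $|r_j(x)-f(x)|\le C\ee^{-2AT}\le C\ee^{-T}$.
\qed

\subsection{Proof of Lemma~\ref{lem:arc}}

Let $h_\pm$ be the analytic extensions of $g(\pm t^N)$.
We claim that there are a sign and a number $\omega$ with $\omega^N=\pm1$ such that $h_+(\omega t)\not\equiv h_\pm(t)$, the two signs being the same.
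Otherwise $h_+$ is invariant under the $N$th roots of unity, so $h_+(t)=G(t^N)$ with $G$ analytic.
Then also $h_-(t)=G(-t^N)$, so $g=G$ near $0$, contrary to the assumption.
Choose an integer $k\ge1$ with $|h_\pm(t)-h_+(\omega t)|\ge ct^k$ for small $t>0$.

Suppose that the error of $r$ is at most $\ee^{-T}$, with $T$ large.
Let $\rho=\ee^{-T/(8k)}$, let $\tilde h$ be the Taylor polynomial of $h_+$ of order $8k$, and put $\varPhi(t)=r(t^N)-\tilde h(t)$.
We have $|h_+-\tilde h|\le C\ee^{-T}$ in the disc $|t|\le\rho$.
So for $\rho^2\le t\le\rho$,
\[
|\varPhi(t)|\le C\ee^{-T},\qquad
|\varPhi(\omega t)|\ge ct^k-C\ee^{-T}\ge c\ee^{-T/4}.
\]
Lemma~\ref{lem:count} with $\lambda=T/2$ gives $T^2/(16k)\le C\deg\varPhi\le C(Nn+8k)$.
Thus $T\le C\sqrt n$.
\qed

\subsection{Proof of Lemma~\ref{lem:geom}}

The argument is a quantitative form of Gonchar's principle that very fast rational approximation forces single-valuedness~\cite{Gonchar74}.

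By (F1) and Baire's theorem, there are a closed ball $V$ in the interior of $I$ and an irreducible $P\in\C[x,y]$ that vanishes on the graph of $f$ over $V$.
Suppose that $P$ has degree one in $y$.
The function $P(x,f(x))$ is analytic along segments, so it vanishes on all of $I$.
Then $f$ is rational, contrary to the assumption.
So $P$ has degree at least two in $y$.

Let $Y$ be the part of $\{P=0\}\subset\C^{s+1}$ lying over the points where the leading coefficient and the discriminant of $P$ are nonzero.
By irreducibility, $Y$ is a connected complex manifold.
After shrinking $V$, it has two sheets $y=f(x)$ and $y=f_2(x)$ over $V$ with $|f-f_2|\ge c$.

Let $r=A/Q$ have degree at most $n$ and error $\varepsilon\le1$, and normalize $\max_V|Q|=1$.
The holomorphic function $\varPsi=A(z)-Q(z)y$ on $Y$ is at most $\varepsilon$ in modulus on the first sheet over $V$.
By (F3), it is at most $C^n$ on any fixed compact set, and hence at most $C^n\varepsilon^\theta$ on the second sheet over $V$.
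Subtracting the values on the two sheets gives
\[
c\le\max_V|Q\,(f-f_2)|\le\varepsilon+C^n\varepsilon^\theta .
\]
Hence $\varepsilon\ge\ee^{-Cn}$.
\qed

\subsection{Proof of Lemma~\ref{lem:alg}}

We show that a fixed proportion of the zeros and poles of certain error functions must cluster at the singular set.
We then conclude as in Bombieri's work on transcendence~\cite{Bombieri}.

\subsubsection*{Step 1: crossing points}
Call an interior point $\xi$ of $I$ a \emph{crossing point} if $\{\varDelta=0\}$ is a smooth hypersurface near $\xi$ and the pieces $f_+$ and $f_-$ of $f$ on its two sides are different analytic functions.

Crossing points are dense in $\varSigma(f)$.
Indeed, suppose that an open ball contains none.
By (F2), $f$ is analytic in the ball outside a closed set of codimension at least two.
The complement of that set is connected and dense, so $f$ equals a single $f_\sigma$ in the ball.

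Choose $k\ge1$ such that every nonzero difference $f_\sigma-f_{\sigma'}$ vanishes to order at most $k$ at every point of $I$.
Let $\xi$ be a crossing point.
Take a closed ball $V$ of vectors $v\in\R^s$ with $|v|\le1$ that point transversally to the side of $f_+$, and on which the lowest homogeneous term of $f_+-f_-$ at $\xi$ does not vanish.
Uniformly for $v\in V$ and small $t>0$,
\begin{equation}
\label{eq:cross}
f(\xi+tv)=f_+(\xi+tv),\qquad |f(\xi-tv)-f_+(\xi-tv)|\ge c_\xi t^k
\end{equation}
with $c_\xi>0$.
Lemma~\ref{lem:arc}, applied on one such line, proves the first assertion.

\subsubsection*{Step 2: clustering}
Now let $n$ run through an infinite sequence for which some $r_n=P_n/Q_n$ has error at most $\ee^{-T}$, where $T=c_0\sqrt n$.
Let $\tilde f_\sigma$ be polynomials of degree $O(T)$ within $\ee^{-T}$ of $f_\sigma$ on $I$.
Let $S_n$ be the product of $Q_n$ and of the nonzero polynomials among the $P_n-Q_n\tilde f_\sigma$.
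Then $\deg S_n\le\kappa n$ for a constant $\kappa$.
We normalize $S_n$ so that its maximum modulus on the complex ball $|z|\le\sqrt s+1$ is $1$.

Fix a crossing point $\xi$.
For $v\in V$, put $\varPhi(t)=(r_n-\tilde f_+)(\xi+tv)$ and $\rho=\ee^{-T/(8k)}$.
By \eqref{eq:cross}, for large $n$ and $\rho^2\le t\le\rho$,
\[
|\varPhi(t)|\le2\ee^{-T},\qquad |\varPhi(-t)|\ge c_\xi\ee^{-T/4}-2\ee^{-T}.
\]
We apply Lemma~\ref{lem:count} with $\lambda=T/2$ and note that $n\sqrt\rho\to0$.
For large $n$, the function $\varPhi$ has at least $c_1n$ zeros and poles in $|t|\le\sqrt\rho$, where
\[
c_1:=c_0^2/(100k)
\]
does not depend on $\xi$.
All of them are zeros of $t\mapsto S_n(\xi+tv)$, which is bounded by $1$ in the unit disc.

Fix $0<\delta<1/4$.
For large $n$ we have $\sqrt\rho\le\delta$.
Dividing by the Blaschke product of these zeros gives $|S_n(\xi+\delta v)|\le(3\delta)^{c_1n}$ for all $v\in V$.
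Now apply (F3) to the polynomial $w\mapsto S_n(\xi+\delta w)$.
With $C_\xi$ independent of $\delta$, we obtain
\begin{equation}
\label{eq:lelong}
\frac1n\log|S_n(z)|\le c_1\log\delta+C_\xi\qquad(z\in\C^s,\ |z-\xi|\le\delta)
\end{equation}
for all large $n$.

\subsubsection*{Step 3: algebraicity}
The plurisubharmonic functions $n^{-1}\log|S_n|$ are bounded above by $\kappa\max\{0,\log|z|\}$, and each has maximum $0$ on a fixed ball.
By the compactness theorem for subharmonic functions~\cite{Hormander,Klimek}, a subsequence converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $u\not\equiv-\infty$ with the same upper bound.
By \eqref{eq:lelong},
\[
u(z)\le c_1\log|z-\xi|+O(1)\qquad(z\to\xi)
\]
at every crossing point $\xi$.

Apply (F7) with $\varphi=(2s/c_1)u$.
The upper bound on $u$ and the mean value inequality show that $F$ has polynomial growth, so $F$ is a polynomial.
Since $\ee^{-\varphi}\ge c|z-\xi|^{-2s}$ is not integrable near $\xi$, the polynomial $F$ vanishes at every crossing point.
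By density, $\varSigma(f)$ lies in the zero set of the nonzero real polynomial $|F(x)|^2$.
\qed

\subsection{Proof of Lemma~\ref{lem:third}}

The series converges in a complex neighborhood of $[-1,1]$, so $f$ is elementary.
Fix a large $j$, and write $k=k_j$ and $k'=k_{j-1}=\log_2k$.
Suppose that $r$ has degree at most $n\le k^3$ and error at most $\ee^{-4k}$.

Restrict $\ee^kr$ to the curve in $I$ given by $x_2=\sum_{i<j}\ee^{-k_i}\tau_{k_i}(x_1)$ and $x_3=\dots=x_s=0$.
We obtain a rational function $\tilde r$ of $x_1$, of degree at most $nk'$, within $2\ee^{-3k}$ of $|\tau_k|$ on $[-1,1]$.

The polynomial $\tau_k$ has at least $(k-1)/2$ zeros $\xi$ with $\tau_k'(\xi)>0$.
At these zeros $\tau_k'(\xi)\ge k$, while $|\tau_k''|\le k^4$ on $[-1,1]$.
Their distances from each other and from $\pm1$ are at least $c/k^2$.
Let $\rho=\ee^{-k/2}$ and $\varPhi(t)=(\tilde r-\tau_k)(\xi+t)$.
For $\rho^2\le t\le\rho$ we have $\tau_k(\xi+t)>0$ and $\tau_k(\xi-t)\le-t$.
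Hence
\[
|\varPhi(t)|\le2\ee^{-3k},\qquad|\varPhi(-t)|\ge\ee^{-k}.
\]

By Lemma~\ref{lem:count} with $\lambda=k$, the function $\tilde r-\tau_k$ has at least $k^2/11$ zeros and poles within $\ee^{-k/4}$ of each $\xi$.
These discs are disjoint, so $2(nk'+k)\ge(k-1)k^2/22$, and therefore $n\ge k^3/(50k')$.
Consequently $R_n(f)\ge\ee^{-4k}$ for $n=\lfloor k^3/(60k')\rfloor$.
For this $n$ we have $k\le C(n\log n)^{1/3}$.
\qed

\subsection{Proof of Theorem~\ref{thm:hardy}}

\subsubsection*{Upper bound}
We use Oka's device of lifting a polynomial polyhedron to a product domain.
Let $\|f\|\le1$.
The shear $\zeta_i\mapsto\zeta_i-q_i(\zeta_1,\dots,\zeta_s)$, $i>s$, preserves volume.
It maps $\varLambda_d^m$ onto a bounded pseudoconvex domain, and it maps the graph $q(\C^s)$ onto a coordinate subspace.
By (F6), there is a holomorphic function $F$ on $\varLambda_d^m$ with $F\circ q=f$ and $\|F\|_{L^2}\le C$.

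Choose $d'=\pi/(2\ell)<d$ with an integer $\ell$.
The distance from $\zeta\in\varLambda_{d'}$ to $\partial\varLambda_d$ is at least $c|1-\zeta^2|$.
So the mean value inequality gives $|F(\zeta)|\le C\prod_i|1-\zeta_i^2|^{-1}$ on $\varLambda_{d'}^m$.
There the function $G(\zeta):=F(\zeta)\prod_i(1-\zeta_i^2)^2$ satisfies
\[
|G(\zeta)|\le C\prod_i|1-\zeta_i^2|^{1/2}.
\]

Apply the operator $A_N$ of Theorem~\ref{thm:TOS} for $d'$ in each variable, and call the result $\tilde G$.
Let $\varepsilon=\exp(-\sqrt{\pi d'N})$.
For fixed real $x$, the functionals $g\mapsto A_Ng(x)$ and $g\mapsto g(x)-A_Ng(x)$ are finite combinations of point evaluations, with norms at most $C$ and $C\varepsilon$.
Replacing the identity by $A_N$ one variable at a time, we get $|G-\tilde G|\le C\varepsilon$ on $(-1,1)^m$.

Put $r:=(\tilde G\circ q)\,W^2/(W^4+\varepsilon)$.
On $\varOmega(q)$ we have $0<W\le1$, $G\circ q=fW^2$, and $|f|\le W^{\mu/2}$.
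Therefore
\[
|r-f|\le\frac{C\varepsilon W^2+\varepsilon W^{\mu/2}}{W^4+\varepsilon}\le C\varepsilon^{\min\{1/2,\,\mu/8\}}.
\]
The degree of $r$ is $O(N)$.
Choosing $N$ proportional to $n$ gives the upper bound.

\subsubsection*{The linear formula}
The denominator $Q$ of $r$ does not depend on $f$ and has no zero on the closure of $\varOmega(q)$.
Consider the $M$-dimensional space $\{P/Q\mid\deg P\le n\}$.
As for Fekete points, choose $x_1,\dots,x_M\in\varOmega(q)$ at which the modulus of its interpolation determinant is at least half the supremum.
By Cramer's rule, the Lagrange functions $\phi_j$ are bounded by $2$ on $\varOmega(q)$.
So the interpolation error is at most $(1+2M)\sup|f-r|$.
The factor $1+2M$ is absorbed by decreasing $c$.

\subsubsection*{Lower bound}
Follow a ray from a point of $\varOmega(q)$ to its first boundary point $\xi$.
This gives a vector $v$ such that $\xi+tv\in\varOmega(q)$ for $0<t\le1$, and $W(\xi+tv)$ vanishes at $t=0$ to some order $e\ge1$.
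Take a rational number $\alpha\ge\mu/2$ for which $e\alpha$ is not an integer.
The function $f=\prod_i(1-q_i^2)^\alpha$ belongs to the space.
Moreover, $f(\xi+t^2v)$ equals $|t|^{2e\alpha}$ times a nonvanishing analytic function near $t=0$.
Lemma~\ref{lem:arc} gives the lower bound.
\qed

\section{Examples}
\label{sec:ex}

The following table applies Theorems~\ref{thm:semialg} and~\ref{thm:piecewise} on the square.
\[
\begin{array}{l|l|l}
f(x_1,x_2) & \text{Property} & R_n(f)\ \text{for large $n$}\\ \hline
x_1^3/(x_1^2+x_2^2) & \text{rational} & 0\\
\sqrt{x_1^4+x_2^4} & \text{arc-analytic} & \exp(-\Theta(n))\\
\sqrt{x_1^2+x_2^2} & \text{not arc-analytic} & \exp(-\Theta(\sqrt n))\\
\sqrt{|x_1|+|x_2^2-x_1^3|^{1/3}} & \text{not arc-analytic} & \exp(-\Theta(\sqrt n))\\
\ee^{x_1}|x_2-x_1^2| & \text{algebraic singular set} & \exp(-\Theta(\sqrt n))\\
|x_2-\sin x_1| & \text{transcendental singular set} & \exp(-o(\sqrt n))
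\end{array}
\]
The second function is arc-analytic because every nonzero analytic arc through the origin has the form $t^k(a(t),b(t))$ with $(a(0),b(0))\ne0$, and along it the function equals $t^{2k}\sqrt{a^4+b^4}$.
It is approximated at a geometric rate although it is not of class $C^2$.

The upper bound $\ee^{-c\sqrt n}$ also holds, in any dimension, for the following continuous semialgebraic functions:
\begin{itemize}
\item the distance to a nonempty semialgebraic set;
\item each ordered eigenvalue of a real symmetric matrix with polynomial entries;
\item the value $\min_{y\in K}p(x,y)$ of a polynomial optimization problem over a nonempty compact semialgebraic set $K$;
\item the function computed by a fixed ReLU network, of any depth.
\end{itemize}

\section{Concluding remarks}
\label{sec:concl}

We have classified the rates of rational approximation of continuous semialgebraic functions on a cube.
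For piecewise analytic functions, we have shown that the root-exponential rate holds precisely when the singular set lies in an algebraic hypersurface.
We have also extended the rate of~\cite{TOS} to Hardy spaces over domains defined by polynomial inequalities.

Several questions remain open.
We have not determined the best constants in the exponents.
The constants produced by Lemmas~\ref{lem:glue} and~\ref{lem:trace} are poor, and the constructions are not meant as practical algorithms.
For a given transcendental singular set, such as that of $|x_2-\sin x_1|$, we know only that $\log(1/R_n(f))$ is at least $cn^{1/3}$ and is $o(n^{1/2})$.
Finally, it would be of interest to extend Theorem~\ref{thm:piecewise} to all continuous subanalytic functions.

\appendix

\section{Proof of Lemma~\ref{lem:blow}}
\label{sec:app}

Steps 1 and 2 adapt the theorem of Bierstone and Milman~\cite{BM90} to a closed cube.

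\subsubsection*{Step 1: resolution}
By (F1) and continuity, $P(x,f(x))=0$ on $I$ for a squarefree polynomial $P$ all of whose irreducible factors involve $y$.
Let $a(x)$ be its leading coefficient in $y$.
Then $F:=af$ is a root of a monic polynomial with coefficients in $\R[x]$ and discriminant $\varDelta_0\not\equiv0$.

Apply (F4) to $\varDelta:=a\varDelta_0\prod_j(1-x_j^2)$.
Let $\psi$ be the inverse of $\pi$ over $\{\varDelta\ne0\}$.
Its components are rational functions whose denominators do not vanish there.
Let $\tilde I\subset X$ be the closure of $\psi(I\setminus\{\varDelta=0\})$.
This set is compact because $\pi$ is proper, and $\pi(\tilde I)\subset I$.

Near a point of $\tilde I$, choose coordinates $u$ as in (F4).
Every factor of $\varDelta\circ\pi$ is then a monomial times a unit.
In particular, each $(1-x_j^2)\circ\pi$ has constant sign on every open orthant.
So $\tilde I$ is locally a union of closed orthants.

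\subsubsection*{Step 2: analyticity}
On the interior of one of these orthants $O$, the roots of the monic polynomial are distinct and $F\circ\pi$ is a continuous root.
By (F5), $F\circ\pi$ is a convergent power series in $|u_1|^{1/N},\dots,|u_s|^{1/N}$ on $O$.
It is also analytic along every analytic arc in $\tilde I$.

Consider the arcs in $O$ on which $|u_i|=t^2$ and the other coordinates are fixed.
The function $|t|^{2k/N}$ is analytic only if $N$ divides $k$.
Hence only integer powers of $u_i$ occur.
Thus $F\circ\pi=h_O$ on $O$ for a convergent power series $h_O(u)$.

Let $O'$ be another of the orthants, and let $u\in O$ be small.
Define an arc by $u_i(t)=u_it$ if $O$ and $O'$ differ in the $i$th sign, and $u_i(t)=u_it^2$ otherwise.
It lies in $O$ for $t\ge0$ and in $O'$ for $t\le0$.
The analytic functions $F(\pi(u(t)))$ and $h_O(u(t))$ agree for $t\ge0$, hence also at $t=-1$.
As $u$ varies, $u(-1)$ fills a neighborhood of $0$ in $O'$.
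So $h_O=h_{O'}$, and we denote this series by $h$.

The function $a\circ\pi$ is a monomial times a unit, and $|h|\le C|a\circ\pi|$ on an orthant.
Therefore $a\circ\pi$ divides $h$.
It follows that, near each point of $\tilde I$, the function $f\circ\pi$ is the restriction to $\tilde I$ of an analytic function on $X$.
These germs are unique because $\tilde I$ is the closure of an open subset of $X$.
They therefore define an analytic function on a neighborhood of $\tilde I$ in $X$.
Composing it with the nearest point projection onto $X$, we extend it to a neighborhood of $\tilde I$ in $\R^m$.

\subsubsection*{Step 3: approximation}
By (F3), there is a polynomial $p$ on $\R^m$ of degree $O(T)$ within $\ee^{-T}$ of $f\circ\pi$ on $\tilde I$.
The rational function $p\circ\psi$ has degree $O(T)$, and it is within $\ee^{-T}$ of $f$ on $I\setminus\{\varDelta=0\}$.
Hence $f$ is weakly approximable with $J=1$ and degree $O(T)$.
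\qed

\end{document}
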